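\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}

\begin{document}

\title{On the large-scale geometry of diffeomorphism groups of the $2$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1\leq k<\infty$, the quasi-isometry class of $\Diff_+^k(\Sp)$ is represented by the word length $|\cdot|_k$ relative to a small identity neighborhood. We estimate this length by two explicit quantities, the winding $W(f)$ and the logarithm $N_j(f)$ of the $C^j$-norm of $f^{\pm1}$:
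\[W(f)+N_k(f)\ \lesssim\ 1+|f|_k\ \lesssim\ (1+W(f))\,N_{k+1}(f).\]
Both bounds are attained. The proof gives a polynomial form of Smale's isotopy theorem. It also shows that on every closed manifold of dimension at least two, a diffeomorphism $C^1$-close to the identity has length $O(N_{k+1})$, which is false in dimension one for $k\geq2$. We deduce criteria for distortion in the word metric. For example, a smooth diffeomorphism of the sphere whose iterates have bounded winding is distorted if and only if its derivatives grow subexponentially.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to describe the large-scale geometry of the groups $\Diff_+^k(\Sp)$, $1\leq k<\infty$, in terms of quantities that can be read off from a single diffeomorphism. Concretely, we ask how many diffeomorphisms $C^k$-close to the identity must be composed to produce a given $f$.

We write $|f|_k$ for this number. It is defined on the identity component $\Diff_0^k(M)$ for any closed manifold $M$. By the theory of Rosendal \cite{rosendal}, the metric $|fg^{-1}|_k$ represents a quasi-isometry class that depends only on the topological group. Following \cite{cohen2}, we call $f$ \textit{$C^k$-distorted} if $|f^n|_k/n\rightarrow0$. An element that is distorted in a finitely generated subgroup of $\Diff_0^k(M)$ is $C^k$-distorted. Only the metric notion is studied here.

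\subsection{Context in Dimensions One and Two}

Cohen \cite{cohen} began the study of these metrics on the interval and circle. He characterized the bounded sets for all $k$, showed that $|f|_1$ is comparable at large scales to $\sup|\log f'|$, and asked how the geometry depends on $k$. In dimension one, the metrics for $k=1$ and $k\geq2$ differ drastically. The total variation of $\log f'$ bounds $|f|_2$ from below, so a $C^1$-small map oscillating $K$ times can have $|f|_2\gtrsim K$. This is the source of the examples of Cohen \cite{cohen2} and Navas \cite{navas} that are distorted in class $C^1$ but not in class $C^2$. See \cite{ebm} and \cite{ebn} for recent work in dimension one.

On surfaces there is a new lower bound, because a map close to the identity can turn one point only a little way around another. Freedman and He \cite{freedmanhe} used rotation to bound from below the number of bi-Lipschitz factors of a spiral, and Franks and Handel \cite{frankshandel} used it to obstruct distortion.

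Upper bounds are harder to find. Avila \cite{avila} and Militon \cite{militon}, following Calegari and Freedman \cite{calegarifreedman}, proved distortion for maps whose iterates return arbitrarily close to the identity in the $C^\infty$ topology. For a general $f$, Smale's theorem \cite{smale} gives $|f|_k<\infty$; see also \cite{fletchermarkovic}. Cutting an isotopy into short pieces is very wasteful, however. Even for a $C^1$-small map, it can use a number of factors that is a power of the $C^k$-norm, while the lower bound is the logarithm of that norm.

\subsection{Main Results}

For a $C^j$-diffeomorphism of a closed manifold, put
\[N_j(f)=\log\left(2+\|f\|_{C^j}+\|f^{-1}\|_{C^j}\right).\]
Now let $f$ be an orientation-preserving homeomorphism of $\Sp=\mathbb{C}\cup\{\infty\}$ and let $p\neq q$. Choose M\"obius maps sending the pairs $(p,q)$ and $(f(p),f(q))$ to $(0,\infty)$. In these coordinates $f$ becomes a homeomorphism $F$ of $\mathbb{C}\setminus\{0\}$ fixing both ends. Hence $\arg(F(z)/z)$ has a continuous determination, and its oscillation does not depend on the choices. The \textit{winding} $W(f)$ is the supremum of this oscillation over all $p\neq q$. It is a variant of the spread of Franks and Handel.

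\begin{thm}[see Theorem \ref{thm_main}] \label{intro_main}
For $1\leq k<\infty$ there is a constant $C$ such that every $f\in\Diff_+^{k+1}(\Sp)$ satisfies
\[C^{-1}\big(W(f)+N_k(f)\big)-C\ \leq\ |f|_k\ \leq\ C\big(1+W(f)\big)N_{k+1}(f).\]
\end{thm}

The content is in the upper bound. Apart from the loss of one derivative, it says that winding and the logarithm of the norm determine the word length up to a quadratic error. One might expect to replace the product by a sum, but this is impossible even for $k=1$.

\begin{thm}[see Theorem \ref{thm_sharp}] \label{intro_sharp}
For every integer $n\geq2$ and even integer $K\geq n^6$ there are smooth diffeomorphisms $f$ and $g$ of $\Sp$, both with $W\asymp n$ and $N_k\asymp N_{k+1}\asymp\log K$, such that
\[|f|_k\asymp n\log K\qquad\text{and}\qquad|g|_k\asymp n+\log K.\]
The implied constants depend only on $k$.
\end{thm}

The upper bound has two ingredients. First, we factor $f$ into $O(1+W(f))$ maps that each change only one coordinate, with polynomial control on their norms. This gives a quantitative version of Smale's theorem.

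\begin{thm}[see Theorem \ref{thm_smale}]
For $2\leq j<\infty$ there is a constant $C$ such that every $f\in\Diff_+^j(\Sp)$ is joined to the identity by a path $f_t$ with $N_j(f_t)\leq CN_j(f)$ for all $t$.
\end{thm}

Second, we show that each factor has logarithmic length. This part works in every dimension greater than one.

\begin{thm}[see Theorem \ref{thm_log}]
Let $M$ be a closed manifold of dimension at least $2$. There is a $C^1$-neighborhood $\mathcal{V}$ of the identity such that $|f|_k\leq C_kN_{k+1}(f)$ for every $k\geq1$ and every $f\in\mathcal{V}$ of class $C^{k+1}$.
\end{thm}

Thus the one-dimensional obstruction from total variation disappears once a second dimension is available. For iterates we obtain the following, where $\Lambda_n=\max_{|j|\leq n}\|Df^j\|_\infty$.

\begin{cor}[see Corollary \ref{cor_distortion}]
Let $f\in\Diff_+^{k+1}(\Sp)$.
\begin{enumerate}
\item If $W(f^n)$ is bounded along a subsequence, then $f$ is $C^k$-distorted if and only if $\log\Lambda_n=o(n)$.
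\item If $|f^n|_1=o(\sqrt{n})$, then $f$ is $C^k$-distorted.
\end{enumerate}
\end{cor}

Statement (2) fails on the interval. There, a smooth map with only parabolic fixed points has $|f^n|_1=O(\log n)$ by \cite{polterovichsodin} and \cite{cohen}, and yet it may be $C^2$-undistorted \cite{navas}. Our results stop short of a full characterization of distortion on the sphere; see Question \ref{q_converse}.

Several ideas are borrowed. The deformation of a direction field in Section 3 is Smale's, and the functions we build from it resemble the time functions of cone fields \cite{fathisiconolfi}. That winding counts the number of elementary factors has discrete precedents, for braids \cite{wiest} and for orthogonal graph drawings \cite{morphs}. In Section 4, the manipulations with commutators of displaced copies come from \cite{avila}, \cite{bip}, \cite{calegarifreedman} and \cite{militon}. The use of a few families of separated cells recalls Kolmogorov's superposition theorem. The example in Theorem \ref{intro_sharp} was suggested by the log-H\"older continuity of rotation numbers \cite{craigsimon}.

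\section{Notation and Preliminaries}

\subsection{Word Metrics}

Let $M$ be a closed smooth manifold embedded in a Euclidean space, and let $\pi$ be the retraction of a tubular neighborhood onto $M$. For each $k\geq1$ fix a small symmetric open identity neighborhood $U_k\subseteq\Diff_0^k(M)$. We assume that $U_k\subseteq U_1$ and that the elements of $U_1$ are $2$-bi-Lipschitz. Let $|f|_k$ be the word length with respect to $U_k$.

For $u\in U_k$ the maps $u_t=\pi((1-t)\id+tu)$ are diffeomorphisms, and $\|u_tu_s^{-1}-\id\|_{C^k}\leq C|t-s|$ uniformly in $u$. So $U_k$ lies in a power of any given identity neighborhood; that is, $U_k$ has the relative property (OB). By \cite{rosendal}, its word metric represents the quasi-isometry class of the group. Shrinking $U_k$ changes $|\cdot|_k$ by at most a constant factor.

\begin{lemma} \label{lemma_chain}
We have $N_k(f)\leq C(1+|f|_k)$. Moreover, if $f$ is a fixed $C^j$-diffeomorphism, then $N_j(f^n)=O(\log(2n\Lambda_n))$.
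\end{lemma}

\begin{proof}
Let $F_i=u_i\cdots u_1$ for $i\leq T$. Suppose the $u_i$ are bounded in $C^j$ and every product of consecutive factors has derivative at most $\Lambda$, where $\Lambda\geq1$. In covariant derivatives, $D^jF_i$ equals $Du_i\cdot D^jF_{i-1}$ plus a polynomial, with bounded coefficients, in the lower derivatives of $F_{i-1}$. Solving this recursion and inducting on $j$ gives $\|F_T\|_{C^j}\leq(2T\Lambda)^C$. Apply this to the product and to its inverse, with $\Lambda=2^T$ for the first claim and $\Lambda=\Lambda_n$ for the second.
\end{proof}

\subsection{Winding}

A compactly supported diffeomorphism of $\R^d$ is called \textit{axial} if it changes only one coordinate. If $F$ is a compactly supported $C^1$-diffeomorphism of $\R^2=\mathbb{C}$, let $\theta_F(a,p)$ be the continuous determination of
\[\arg\frac{F(a)-F(p)}{a-p},\qquad a\neq p,\]
which tends to $0$ as $a\rightarrow\infty$. Writing $F=(F_1,F_2)$, let $\alpha_F$ be the compactly supported continuous determination of $\arg\nabla F_1$.

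\begin{lemma} \label{lemma_winding}
\begin{enumerate}
\item $W(fg)\leq W(f)+W(g)$ and $W(f^{-1})=W(f)$, and $W$ vanishes on M\"obius maps.
\item If $U_1$ is small enough, then $W(f)\leq\pi|f|_1$.
\item For $F$ as above, $\|\alpha_F\|_\infty\leq W(F)\leq4\|\theta_F\|_\infty$.
\item If $F$ is axial or $\|DF-I\|_\infty\leq1/2$, then $W(F)\leq4\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is immediate from the definition.

For (2), let $u\in U_1$. The quotient of two values of the function $F(z)/z$ in the definition of $W(u)$ is the factor by which $u$ multiplies a cross-ratio. After a rotation of the sphere, the four points concerned lie in a fixed disc of $\mathbb{C}$. The factor is then a product of four difference quotients or their inverses, each close to $1$. It therefore has positive real part, and $W(u)\leq\pi$.

For (3), take $q=\infty$ in the definition of $W(F)$. The argument considered there is $\theta_F(\cdot,p)$, so $\|\theta_F\|_\infty\leq W(F)$. For finite $p$ and $q$ it is $\theta_F(\cdot,p)-\theta_F(\cdot,q)$, which gives the upper bound. Next, $(\partial_yF^{-1})(F(z))$ is a positive multiple of $i\nabla F_1(z)$. Hence $\alpha_F(z)$ is the limit of $\theta_{F^{-1}}(F(z)+is,F(z))$ as $s\downarrow0$, and $\|\alpha_F\|_\infty\leq W(F^{-1})=W(F)$.

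In either case of (4), a difference quotient of $F$ is never a negative real number. So $|\theta_F|<\pi$.
\end{proof}

\subsection{Polynomial Bounds}

In Sections 3 and 4, $k\geq1$ is fixed and $L\geq2$ is a parameter. We write $L^{O(1)}$ for a quantity at most $L^C$, and $L^{-O(1)}$ for a quantity at least $L^{-C}$. Such exponents, and the constants in $O(\cdot)$, may depend on $M$, on $k$, on the order of the derivative being estimated, and on the exponents in the hypotheses. They never depend on $L$ or on the particular maps.

Let $Q=[-1,1]^d$. A \textit{box} is a cube $[-R,R]^d$ with $1\leq R=L^{O(1)}$. A $C^{k+1}$-diffeomorphism supported in a box is \textit{moderate} if it and its inverse have $C^{k+1}$-norm $L^{O(1)}$ there. A smooth map between Euclidean spaces is \textit{tame} if its $C^j$-norm is $L^{O(1)}$ on each box, for each $j$. A \textit{tame diffeomorphism} is also required to have a tame inverse.

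Both classes are closed under products of $O(1)$ factors. For a diffeomorphism supported in a box, the bounds on the inverse follow from those on the map together with a lower bound $L^{-O(1)}$ on its Jacobian.

\section{Factoring Diffeomorphisms of the Plane and Sphere}

In this section $d=2$ and $\eta=\pi/10$. Smale's proof deforms the direction field of $\nabla F_1$ to a constant field and integrates the intermediate fields. This gives poor estimates, since the holonomy of an intermediate field may distort exponentially in $L$. We ask only for functions whose gradients point in approximately the right directions.

\begin{lemma} \label{lemma_time}
There is a fixed disc $B\supseteq Q$ with the following property. Let $\alpha:\R^2\rightarrow\R$ be a $C^1$-function supported in $Q$, with $|\nabla\alpha|\leq L^{O(1)}$. Then there is a tame function $v$, equal to $x$ outside $B$, such that $|\nabla v|\geq L^{-O(1)}$ and the angle between $\nabla v$ and $e^{i\alpha}$ is everywhere at most $\eta$.
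\end{lemma}

\begin{proof}
Let $S(z)$ be the closed convex sector of half-angle $\eta/2$ around $e^{i\alpha(z)}$.

We first construct a fixed function that handles the region far from $Q$. Put $\kappa=\sin(\eta/2)$, $a(z)=(5-\kappa|z|)_+$ and $\psi_0=\operatorname{sgn}(x)(|x|-a)_+$. This function is Lipschitz. Almost everywhere its gradient is $0$ or $(1,0)\pm\nabla a$, and $|\nabla a|\leq\kappa$. Let $\psi$ be its convolution with a fixed even mollifier supported in the unit disc. Then $\psi$ vanishes near $Q$ and equals $x$ for $|z|\geq R_0=5/\kappa+1$. Moreover $\nabla\psi(z)\in S(z)$ for all $z$. Let $B$ be the disc of radius $R_0+2$ about the origin.

The vector field $ie^{i\alpha}$ has no zeros and is vertical outside $Q$. By the Poincar\'e--Bendixson theorem it has no bounded half-orbit, so each orbit is a properly embedded line. For $p\in B$ let $\ell_p$ be the orbit through $p$. Let $H_p$ be the indicator function of the side of $\ell_p$ into which $e^{i\alpha}$ points.

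Choose $\rho=L^{-O(1)}$, $\rho\leq1$, with $\rho\|\nabla\alpha\|_\infty\leq\eta/2$. Let $\phi_\rho=\rho^{-2}\phi(\cdot/\rho)$, where $\phi$ is a fixed mollifier that is positive exactly on the open unit disc. The distributional gradient of $H_p$ is $e^{i\alpha}$ times arclength on $\ell_p$, so
\[\nabla(H_p*\phi_\rho)(z)=\int_{\ell_p}\phi_\rho(z-w)\,e^{i\alpha(w)}\,ds(w)\in S(z).\]
If $|z-p|\leq\rho/4$, an arc of $\ell_p$ of length $\rho/2$ lies within $\rho/2$ of $z$. The component of this gradient along $e^{i\alpha(z)}$ is then at least an absolute constant $c>0$. Also $\|H_p*\phi_\rho\|_{C^j}\leq C_j\rho^{-j}$, simply because $0\leq H_p\leq1$.

Let $V$ be the sum of the functions $H_p*\phi_\rho$ over a $\rho/4$-dense subset of $B$ with $O(\rho^{-2})$ points. Then $V$ is tame, $\nabla V(z)\in S(z)$, and $|\nabla V|\geq c$ on $B$.

Finally let $\chi$ be a fixed cutoff supported in $B$ and equal to $1$ near $\{|z|\leq R_0\}$, and put $v=\psi+\epsilon\chi V$. For $|z|\leq R_0$ we have $\nabla v\in S(z)$ and $|\nabla v|\geq c\epsilon$. For $|z|\geq R_0$ we have $|\nabla v-(1,0)|\leq\epsilon L^{O(1)}$. A suitable $\epsilon=L^{-O(1)}$ finishes the proof.
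\end{proof}

\begin{prop} \label{prop_factor}
A moderate diffeomorphism $F$ supported in $Q$ is a product of $O(1+W(F))$ moderate axial diffeomorphisms supported in $B$. It is also joined to the identity by a path of moderate diffeomorphisms supported in $B$.
\end{prop}

\begin{proof}
Let $\alpha=\alpha_F$. Since $k+1\geq2$, this is a $C^1$-function with $|\nabla\alpha|\leq L^{O(1)}$. By Lemma \ref{lemma_winding} there is a positive integer $m=O(1+W(F))$ with $\|\alpha\|_\infty/m\leq\eta$.

For $0<j<m$, let $u_j$ be the function given by Lemma \ref{lemma_time} for $j\alpha/m$. The same lemma, with the plane turned through a right angle, gives a function $w_j$ which equals $y$ outside $B$ and whose gradient is within angle $\eta$ of $ie^{ij\alpha/m}$. The bounds are uniform in $j$ and $m$. Put $(u_0,w_0)=(x,y)$ and $(u_m,w_m)=F$, and define
\[\Phi_j=(u_j,w_j),\qquad\Psi_j=(u_{j+1},w_j).\]

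For $j<m$, the oriented angle between the gradients of the two components of either map is within $3\eta<\pi/2$ of $\pi/2$. So all these maps have Jacobian at least $L^{-O(1)}$. They equal the identity outside $B$, so they are proper local diffeomorphisms of the plane, and hence moderate diffeomorphisms.

The map $\Psi_j\Phi_j^{-1}$ changes only $x$, and $\Phi_{j+1}\Psi_j^{-1}$ changes only $y$. The product of these $2m$ maps is $F$. For the path, interpolate linearly from $\Phi_j$ to $\Psi_j$ and from $\Psi_j$ to $\Phi_{j+1}$. Only one component varies at a time, so the Jacobian is interpolated linearly too.
\end{proof}

We pass to the sphere by making a diffeomorphism trivial on a small disc.

\begin{lemma} \label{lemma_sphere}
Let $f\in\Diff_+^{k+1}(\Sp)$ and $\log L=N_{k+1}(f)$. Then
\[f=O_1\,G\,(\iota^{-1}F\iota)\,O_2,\]
where $O_1,O_2$ are rotations, $\iota(z)=\rho/z$ with $L^{-O(1)}\leq\rho\leq1$, and $G,F$ are moderate diffeomorphisms supported in $Q$. Moreover $W(G)\leq12\pi$ and $W(F)\leq W(f)+12\pi$.
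\end{lemma}

\begin{proof}
By the singular value decomposition we may choose the rotations so that $f_0=O_1^{-1}fO_2^{-1}$ fixes $0$ and has derivative $\operatorname{diag}(\lambda_1,\lambda_2)$ there, with $\lambda_i>0$. Then $|\log\lambda_i|=O(\log L)$.

Let $\chi$ be a fixed cutoff supported in $Q$ and equal to $1$ near $0$. Let $G_1$ be the product of the flows of $\chi x\partial_x$ and $\chi y\partial_y$ at times $\log\lambda_1$ and $\log\lambda_2$. These two flows are axial, and they are moderate by Lemma \ref{lemma_chain}.

The map $h=G_1^{-1}f_0$ is tangent to the identity at $0$. It has $C^{k+1}$-norm $L^{O(1)}$ on a disc of radius $L^{-O(1)}$. Hence, for a suitable $r=L^{-O(1)}$, the map
\[G_2=\id+\chi(\cdot/r)(h-\id)\]
is moderate and satisfies $\|DG_2-I\|_\infty\leq1/2$. Now $G=G_1G_2$ agrees with $f_0$ on a disc $|z|\leq\rho$ with $\rho=L^{-O(1)}$. So $F=\iota G^{-1}f_0\iota^{-1}$ is supported in the unit disc and is moderate. The winding estimates follow from Lemma \ref{lemma_winding}.
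\end{proof}

\begin{thm} \label{thm_smale}
For $2\leq j<\infty$, every $f\in\Diff_+^j(\Sp)$ is joined to the identity by a path $f_t$ with $N_j(f_t)\leq C_jN_j(f)$.
\end{thm}

\begin{proof}
Take $k=j-1$ in Lemma \ref{lemma_sphere}. Join $G$ and $F$ to the identity by Proposition \ref{prop_factor}, and join $O_1,O_2$ to the identity through rotations.
\end{proof}

\section{Bounding the Length of Axial Diffeomorphisms}

In this section $M$ has dimension $d\geq2$. We show that a moderate axial diffeomorphism has length $O(\log L)$. Shears are easy, because a linear conjugation makes them small. Starting from shears, we produce any tame axial map on a union of thin columns, with no control elsewhere. Commutators then remove the uncontrolled part.

Identify a neighborhood of $Q$ with an open subset of $M$ by a fixed chart. A $C^k$-diffeomorphism $g$ of $\R^d$ supported in a box $[-R,R]^d$ is \textit{cheap} if the rescaled map $g(R\,\cdot)/R$, regarded as a diffeomorphism of $M$, has length $O(\log L)$. The choice of box does not matter, because changing $R$ conjugates the rescaled map by a fixed flow at time $O(\log L)$.

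Inverses and products of $O(1)$ cheap maps are cheap. So are the time-$t$ maps of a fixed smooth compactly supported vector field, for $|t|=O(\log L)$. There is also a constant $c_0>0$ such that
\begin{equation} \label{eq_small}
\supp g\subseteq[-R,R]^d\ \text{ and }\ \|g-\id\|_{C^k}\leq c_0R^{-k}\quad\Longrightarrow\quad g\text{ is cheap},
\end{equation}
since the rescaled map then lies in $U_k$.

A map is \textit{realizable} on a subset of a box if it agrees there with a cheap diffeomorphism. Realizable maps can be composed. If $g$ is cheap and a diffeomorphism $a$ is realizable on $\supp g$, then $aga^{-1}$ is cheap.

We write points as $(x,y)\in\R^{d-1}\times\R$, and call a map \textit{vertical} if it changes only $y$. Everything proved for vertical maps holds, with the same proof, in each coordinate direction. A \textit{shear} adds to one coordinate a function of the others.

\begin{lemma} \label{lemma_shear}
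The following maps are realizable.
\begin{enumerate}
\item Diagonal linear maps with entries between $L^{-O(1)}$ and $L^{O(1)}$, on every box.
\item Tame shears, on every box.
\item The map replacing $x_1$ by $m_\lambda(x_1)=\lambda x_1/(1+(\lambda-1)x_1)$, where $1\leq\lambda=L^{O(1)}$, on the part of a box where $0\leq x_1\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2), rescale so that the box and its image lie in $Q$. Let $D^t$ be the flow of a fixed compactly supported field equal to $-y\partial_y$ on $Q$. For $t\geq0$ it acts on $Q$ as $(x,e^{-t}y)$. This realizes contractions of one coordinate, and its inverse realizes expansions, proving (1).

Let $\sigma(x,y)=(x,y+\varphi(x))$ be a tame shear, and let $\chi$ be a fixed cutoff equal to $1$ on $Q$. For a suitable $t=O(\log L)$, the map $u(x,y)=(x,y+e^{-t}\varphi(x)\chi(x,y))$ satisfies \eqref{eq_small}. On the given box, $\sigma=D^{-t}uD^t$. This proves (2).

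For (3), contract the other coordinates into $[-1,1]$ by (1). Follow a fixed field equal to $x_1(1-x_1)\partial_{x_1}$ on $Q$ for time $\log\lambda$, and then undo the contraction.
\end{proof}

A sufficiently good approximation can be made exact.

\begin{lemma} \label{lemma_correct}
Let $A$ be a tame diffeomorphism of $\R^d$ and $X$ a compact subset of a box. There is a constant $C_0$, depending only on the exponents of $A$ and of the box, with the following property. If $0<\rho\leq1$ and a cheap map $g$ satisfies $\|g-A\|_{C^k}\leq\rho^kL^{-C_0}$ on the $\rho$-neighborhood of $X$, then $A$ is realizable on $X$.
\end{lemma}

\begin{proof}
Choose a cutoff $\chi$ supported in that neighborhood, equal to $1$ on $X$, with $\|\chi\|_{C^k}=O(\rho^{-k})$. Put $w=\id+(\chi\cdot(g-A))\circ A^{-1}$. This map is supported in a box, and $\|w-\id\|_{C^k}\leq L^{O(1)-C_0}$. For large $C_0$ it is a cheap diffeomorphism by \eqref{eq_small}. On $X$ we have $A=w^{-1}g$.
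\end{proof}

The next lemma is where the second dimension is essential.

\begin{lemma} \label{lemma_line}
If $h$ is a tame increasing diffeomorphism of $\R$, then $(x,y)\mapsto(x,h(y))$ is realizable on every box.
\end{lemma}

\begin{proof}
We use the auxiliary coordinate $p=x_1$, leave $x_2,\ldots,x_{d-1}$ alone, and work on the unit neighborhood of the given box. Let $\epsilon>0$ be small. Perform, in order, the operations
\[p\mapsto\epsilon p,\qquad p\mapsto p+h(y)-y,\qquad y\mapsto y+p,\qquad p\mapsto p-y+h^{-1}(y).\]
Their composition sends $(p,y)$ to $(h^{-1}(Y)-y,\,Y)$, where $Y=h(y)+\epsilon p$. The first coordinate is approximately $\epsilon p/h'(y)$, and we must remove the factor $1/h'(y)$.

Let $c=h'\circ h^{-1}$. Choose $16\leq\lambda=L^{O(1)}$ such that $\lambda^{-1/2}\leq c\leq\lambda^{1/2}$ on the relevant interval. There the function
\[q=\frac{\sqrt{\lambda/c}-1}{\lambda-1}\]
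takes values in $[1/\lambda,1/2]$ and satisfies $m_\lambda'(q)=c$. Extend it to a tame function. Continue with the operations
\[p\mapsto p+q(y),\qquad p\mapsto m_\lambda(p),\qquad p\mapsto p-m_\lambda(q(y)),\qquad p\mapsto p/\epsilon.\]
If $\epsilon$ is a small enough power of $L$, then $m_\lambda$ is applied only within $[0,1]$. All eight operations are then realizable by Lemma \ref{lemma_shear}. Their composition is
\[(p,y)\mapsto\big(\Psi(\epsilon p,y)/\epsilon,\ h(y)+\epsilon p\big),\]
where, with $Y=h(y)+s$,
\[\Psi(s,y)=m_\lambda\big(q(Y)+h^{-1}(Y)-y\big)-m_\lambda(q(Y)).\]
The function $\Psi$ does not depend on $\epsilon$, and its derivatives are $L^{O(1)}$ for $|s|\leq L^{-O(1)}$. It satisfies $\Psi(0,y)=0$ and $\partial_s\Psi(0,y)=1$. So the composition is within $\epsilon L^{O(1)}$ of $(p,h(y))$ in $C^k$. Choose $\epsilon=L^{-O(1)}$ small enough to apply Lemma \ref{lemma_correct} with $\rho=1$.
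\end{proof}

Let $0<\delta\leq1$. For $i\in\Z^{d-1}$ with $|\delta i|_\infty\leq2$, let $I_i\subseteq I_i^+$ be the closed cubes centered at $\delta i$ with half-sides $2\delta/3$ and $3\delta/4$. Divide the indices into $2^{d-1}$ classes $\nu$ according to the parities of their coordinates. Within one class, the cubes $I_i^+$ are at least $\delta/2$ apart. Given a constant $R\geq1$, put
\[\Sigma_\nu=\bigcup_{i\in\nu}I_i\times[-R,R].\]

\begin{lemma} \label{lemma_columns}
Let $A$ be a tame vertical diffeomorphism supported in $Q$. For a suitable $\delta=L^{-O(1)}$, the map $A$ is realizable on each $\Sigma_\nu$.
\end{lemma}

\begin{proof}
\textit{Step 1.} Let $\delta=L^{-O(1)}$ and $1\leq H=L^{O(1)}$ be arbitrary. We claim that two kinds of maps are realizable on $\bigcup_{i\in\nu}I_i^+\times[-H,H]$. On the $i$-th column they are given by
\[(x,\,y+P(x-\delta i))\qquad\text{and}\qquad(x,\,c_i(y)).\]
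Here $P$ is a polynomial of bounded degree with coefficients of size $L^{O(1)}$, and the $c_i$ are increasing diffeomorphisms of $\R$, tame uniformly in $i$.

A map of the first kind extends to a tame shear. For the second kind, choose $H\leq H'=L^{O(1)}$ with $|c_i|\leq H'$ on $[-H,H]$. Number the indices in $\nu$ by $n(i)=1,2,\ldots$, and take a tame shear $\sigma$ that raises the $i$-th column by $3H'n(i)$. The columns now lie at disjoint heights. Prescribe
\[c(y+3H'n(i))=c_i(y)+3H'n(i),\qquad|y|\leq H.\]
This leaves gaps of length at least $1$ in both domain and range, so it extends to a tame diffeomorphism $c$ of $\R$. Indeed, in each gap we may cut off the prescribed derivatives within distance $L^{-O(1)}$ of the ends, and fill in by a positive function with the correct integral. The desired map is the conjugate of $(x,c(y))$ by $\sigma^{-1}$, which is realizable by Lemmas \ref{lemma_shear} and \ref{lemma_line}.

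\textit{Step 2.} Fix $i$, and for $t\in\R^{d-1}$ write $A(\delta i+t,y)=(\delta i+t,A_t(y))$. Let $T_s(y)=y+s$. We construct a family $\tilde{A}_t$ that agrees with $A_t$ to order $2k$ at $t=0$. It will be a product of $O(1)$ factors. Each factor is either a tame diffeomorphism independent of $t$, or a translation by a monomial in $t$.

Start with $\tilde{A}_t=A_0$. Suppose that for some $j\geq1$ we have, in multi-index notation,
\[\tilde{A}_t^{-1}A_t(y)=y+\sum_{|a|=j}t^a\beta_a(y)+O(|t|^{j+1}),\]
with tame functions $\beta_a$ supported in $[-1,1]$. Choose $b=L^{O(1)}$, independent of $i$, with $b+\beta_a\geq1$. Let $c_a$ be the inverse of $y\mapsto\int_0^y(b+\beta_a)^{-1}$. Then $c_a$ is a tame diffeomorphism, and $c_aT_sc_a^{-1}$ is the flow of $(b+\beta_a)\partial_y$. Therefore
\[\Big(\prod_{|a|=j}c_a\,T_{t^a}\,c_a^{-1}\,T_{-bt^a}\Big)(y)=y+\sum_{|a|=j}t^a\beta_a(y)+O(|t|^{2j}).\]
Multiply $\tilde{A}_t$ on the right by this product. Since $2j\geq j+1$, the terms of order $j$ disappear. For $|y|>1$ the product fixes $y$ when $t$ is small, so the next coefficients are again supported in $[-1,1]$. We stop after $j=2k$.

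\textit{Step 3.} No bound in Step 2 involves $\delta$. By Taylor's theorem, the function $\tilde{A}_t(y)-A_t(y)$ has $C^k$-norm at most $L^{C_1}\delta^{k+1}$ on the set $|t|_\infty\leq\delta$, $|y|\leq R+1$, with $C_1$ independent of $\delta$.

By Step 1, the maps $(x,\tilde{A}_{x-\delta i}(y))$ on the columns $I_i^+\times[-R-1,R+1]$, $i\in\nu$, are restrictions of a single cheap diffeomorphism. These columns contain the $\rho$-neighborhood of $\Sigma_\nu$ for $\rho=\delta/12$. Choose $\delta=L^{-O(1)}$ with $L^{C_1}\delta^{k+1}\leq\rho^kL^{-C_0}$, and apply Lemma \ref{lemma_correct}.
\end{proof}

We write $[A,A']=AA'A^{-1}A'^{-1}$.

\begin{lemma} \label{lemma_commutator}
If $A$ and $A'$ are tame axial diffeomorphisms supported in a box, then $[A,A']$ is cheap.
\end{lemma}

\begin{proof}
Rescale so that both maps are supported in $Q$. Suppose $A$ is vertical, and let $\tau(x,y)=(x,y+3)$. We first show that $A^\#=A\cdot\tau A^{-1}\tau^{-1}$ is cheap.

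Fix a smooth compactly supported vertical diffeomorphism $E$, the time-one map of a flow, which equals $(x,y/2)$ on $[-3,3]^{d-1}\times[-30,30]$. Choose the constant $R$ so that $E$ is supported in $|y|\leq R-6$. Let $\delta$ be given by Lemma \ref{lemma_columns}. Choose tame functions $\varphi_\nu\geq0$, supported in $\bigcup_{i\in\nu}I_i$, whose sum is at most $3$ everywhere and equals $3$ on $[-1,1]^{d-1}$. Put
\[\sigma_\nu(x,y)=(x,y+2\varphi_\nu(x)),\qquad b_\nu=\sigma_\nu E\sigma_\nu^{-1}E^{-1}.\]

The map $b_\nu$ is cheap, because $E$ is cheap and $\sigma_\nu$ is realizable on its support. It is supported in $\Sigma_\nu$. For $|y|\leq4$, direct computation gives $b_\nu(x,y)=(x,y+\varphi_\nu(x))$. So the cheap map $b=\prod_\nu b_\nu$ equals $\tau$ on $Q$.

By Lemma \ref{lemma_columns}, each $Ab_\nu A^{-1}$ is cheap. Hence so is
\[\Big(\prod_\nu Ab_\nu A^{-1}\Big)b^{-1}=A\cdot bA^{-1}b^{-1}=A^\#.\]

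Apply the same argument to $A'$, translating by $-3$ in its own coordinate direction. We obtain cheap maps $A^\#$ and $A'^\#$ which equal $A$ and $A'$ on $Q$. Outside $Q$ they are supported in two cubes that are disjoint from each other and from $Q$. Therefore $[A,A']=[A^\#,A'^\#]$.
\end{proof}

\begin{prop} \label{prop_axial}
Every moderate axial diffeomorphism is cheap.
\end{prop}

\begin{proof}
Let $g$ be moderate and vertical. Its convolution $g_\epsilon$ with an even mollifier at scale $\epsilon\leq1$ is vertical and supported in a box. The lower bound on the vertical derivative is preserved, so $g_\epsilon$ is moderate uniformly in $\epsilon$. Also $\|g-g_\epsilon\|_{C^k}\leq\epsilon L^{O(1)}$. For a suitable $\epsilon=L^{-O(1)}$, the map $gg_\epsilon^{-1}$ satisfies \eqref{eq_small} and $g_\epsilon$ is tame. So we may assume that $g$ is tame and, after rescaling, supported in $\frac12Q$.

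Let $J$ be a large integer, to be chosen of size $L^{O(1)}$. Put $g_t=(1-t)\id+tg$ and $\gamma_j=g_{j/J}\,g_{(j-1)/J}^{-1}$. For a map $h$ supported in $Q$, let $h^{(j)}$ be its conjugate by the translation $x_1\mapsto x_1+3j$. Let $\tau$ be a tame axial diffeomorphism, supported in a box, which adds $3$ to $x_1$ on $[-4J,4J]^d$. Then
\[\Big[\prod_{j=1}^Jg_{j/J}^{(j)}\,,\ \tau\Big]=\Delta\cdot(g^{-1})^{(J+1)},\qquad\text{where}\quad\Delta=\prod_{j=1}^J\gamma_j^{(j)}.\]
The left side is cheap by Lemma \ref{lemma_commutator}, and translations are realizable. It remains to show that $\Delta$ is cheap.

Say that a vertical map has \textit{order} $\epsilon$ if it has the form $(x,y+\epsilon\varphi(x,y))$, where $\varphi$ is supported in $\{|x|_\infty\leq4J,\ |y|\leq1\}$ and all its derivatives are $L^{O(1)}$ with exponents independent of $J$. The map $\Delta$ has order $1/J$.

Consider a map of order $s^2$, with corresponding function $\varphi$, and write a prime for $\partial_y$. For small $s$, Taylor's theorem gives
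\[[\,y+sX,\ y+sY\,]=y+s^2(X'Y-XY')+O(s^3),\]
with polynomial bounds on the derivatives of the remainder in terms of those of $X$ and $Y$. Let $\chi$ be a cutoff with bounded derivatives, supported in a box and in $|y|\leq3$, and equal to $1$ on $\{|x|_\infty\leq4J,\ |y|\leq2\}$. For the two pairs
\[(X,Y)=(y\varphi/2,\ \chi)\qquad\text{and}\qquad(X,Y)=(y\chi,\ \varphi/2),\]
the coefficients of $s^2$ are $(\varphi+y\varphi')/2$ and $(\varphi-y\varphi')/2$. Their sum is $\varphi$. Both commutators are supported within vertical distance $O(s)$ of $\supp\varphi$. So a map of order $s^2$ is the product of two commutators of vertical maps and a map of order $s^3$, provided the support stays in $|y|\leq1$.

Apply this $n$ times to $\Delta$, where $n$ is the least integer with $(3/2)^n\geq k+1$. The support starts in $|y|\leq1/2$, so it stays in $|y|\leq1$ when $J$ is a large power of $L$. We obtain $\Delta$ as a product of $2n$ commutators and a map $\Delta'$ supported in $[-4J,4J]^d$, with
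\[\|\Delta'-\id\|_{C^k}\leq L^{C}J^{-k-1}\]
and $C$ independent of $J$. Choose $J=L^{O(1)}$ so large that $\Delta'$ satisfies \eqref{eq_small}. The $2n$ commutators are cheap by Lemma \ref{lemma_commutator}.
\end{proof}

\begin{thm} \label{thm_log}
Let $\dim M\geq2$. There is a $C^1$-neighborhood $\mathcal{V}\subseteq U_1$ of the identity such that $|f|_k\leq C_kN_{k+1}(f)$ for every $k\geq1$ and every $f\in\mathcal{V}$ of class $C^{k+1}$.
\end{thm}

\begin{proof}
Let $\log L=N_{k+1}(f)$. Take a finite partition of unity $\chi_1,\ldots,\chi_m$, with each $\chi_j$ supported in the cube $Q$ of some chart. Put
\[f_j=\pi\big(\id+(\chi_1+\cdots+\chi_j)(f-\id)\big).\]
If $\mathcal{V}$ is small, each $f_{j-1}^{-1}f_j$ is moderate, $C^1$-close to the identity, and supported in $\supp\chi_j$. The product of these maps is $f$.

Write one of them in its chart as $(g_1,\ldots,g_d)$, with coordinates $z_1,\ldots,z_d$. The maps $G_l=(g_1,\ldots,g_l,z_{l+1},\ldots,z_d)$ are also $C^1$-close to the identity, so they are moderate diffeomorphisms. Each $G_lG_{l-1}^{-1}$ is axial, and Proposition \ref{prop_axial} applies.
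\end{proof}

\section{Estimating the Word Metric on $\Diff_+^k(\Sp)$}

\begin{thm} \label{thm_main}
For $1\leq k<\infty$ there is a constant $C$ such that every $f\in\Diff_+^{k+1}(\Sp)$ satisfies
\[C^{-1}\big(W(f)+N_k(f)\big)-C\ \leq\ |f|_k\ \leq\ C\big(1+W(f)\big)N_{k+1}(f).\]
\end{thm}

\begin{proof}
The lower bound follows from Lemmas \ref{lemma_chain} and \ref{lemma_winding}, since $|f|_1\leq|f|_k$.

For the upper bound, decompose $f$ as in Lemma \ref{lemma_sphere}. The rotations have bounded length. The map $\iota$ is a rotation composed with a dilation, so it has length $O(\log L)$. By Proposition \ref{prop_factor}, the maps $G$ and $F$ are products of $O(1+W(f))$ moderate axial maps supported in $B$. By Proposition \ref{prop_axial}, each of these has length $O(\log L)=O(N_{k+1}(f))$.
\end{proof}

\begin{cor} \label{cor_distortion}
Let $f\in\Diff_+^{k+1}(\Sp)$. Then
\[|f^n|_k=O\big((1+W(f^n))\log(2n\Lambda_n)\big).\]
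In particular:
\begin{enumerate}
\item If $W(f^n)$ is bounded along a subsequence, then $f$ is $C^k$-distorted if and only if $\log\Lambda_n=o(n)$.
\item If $|f^n|_1=o(\sqrt{n})$, then $f$ is $C^k$-distorted.
\item If $\Lambda_n$ grows polynomially, then $W(f^n)\lesssim|f^n|_k\lesssim(1+W(f^n))\log(2n)$.
\end{enumerate}
On any closed manifold of dimension at least $2$, a map $f\in\Diff_0^{k+1}(M)$ with $f^n\in\mathcal{V}$ for infinitely many $n$ is $C^k$-distorted.
\end{cor}

\begin{proof}
The estimate combines Theorem \ref{thm_main} with Lemma \ref{lemma_chain}. The limit of $|f^n|_k/n$ exists by subadditivity, so it may be computed along a subsequence. We also have
\[W(f^n)\leq\pi|f^n|_1,\qquad\log\Lambda_n\leq(\log2)\max_{j\leq n}|f^j|_1.\]
Statements (1)--(3) follow.

In the last statement, $\|Df^{\pm n}\|_\infty\leq2$ for infinitely many $n$. Subadditivity gives $\log\Lambda_n=o(n)$, and we apply Theorem \ref{thm_log} and Lemma \ref{lemma_chain} along those $n$.
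\end{proof}

It remains to show that the product in Theorem \ref{thm_main} is necessary. The reason is that among many nested annuli, one must stay thin throughout a short factorization, and a thin annulus can be twisted only slowly.

We say that an annulus has modulus $m$ if it is conformally equivalent to $(\R/\Z)\times(0,m)$. We use three classical facts, for which see \cite{ahlfors}. A $4$-quasiconformal map changes extremal lengths and moduli by a factor at most $4$. The moduli of disjoint essential subannuli sum to at most the modulus of the whole annulus. Finally, by Teichm\"uller's theorem, an annulus separating $\{a,b\}$ from $\{c,e\}$ has modulus at most
\begin{equation} \label{eq_teich}
\frac{1}{2\pi}\log\left(16+16\,\frac{|a-c|\,|b-e|}{|a-b|\,|c-e|}\right),
\end{equation}
where distances are chordal.

\begin{lemma} \label{lemma_strip}
In the strip $\R\times(0,m)$, let $\lambda$ be the extremal length of the curves joining the ray $(-\infty,0]\times\{0\}$ to the ray $[s,\infty)\times\{m\}$. Then $s/m\leq\lambda\leq2+s_+/m$.
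\end{lemma}

\begin{proof}
If $s>0$, every such curve crosses the rectangle $[0,s]\times[0,m]$ horizontally. This gives the lower bound.

For $0<t<m$, consider the polygonal curve with vertices
\[(-t,0),\quad(-t,t),\quad(s_++m-t,t),\quad(s_++m-t,m).\]
These curves are disjoint, belong to the family, and have length $s_++2m$. Their sides move at unit normal speed as $t$ varies. If a conformal metric gives each of them length at least $1$, then by the Cauchy--Schwarz inequality its area is at least $m/(s_++2m)$. This gives the upper bound.
\end{proof}

Fix a smooth $2$-periodic function $\beta:\R\rightarrow[0,1]$ which equals $0$ near the even integers and $1$ near the odd integers. For an integer $n\geq1$ and an even integer $K\geq2$, define
\[f_{n,K}(z)=z\exp\big(2\pi in\,\beta(K(|z|-1))\big)\qquad\text{for }1\leq|z|\leq2,\]
and extend by the identity. This map fixes the circles $|z|=1+j/K$ pointwise. It twists each of the $K$ annuli between them $n$ times, in alternating directions.

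\begin{thm} \label{thm_sharp}
Let $n\geq2$ and let $K\geq n^6$ be even. The maps $f=f_{n,K}$ and $g(z)=K\cdot f_{n,2}(z)$ both satisfy $W\asymp n$ and $N_k\asymp N_{k+1}\asymp\log K$. Moreover $|f|_k\asymp n\log K$ and $|g|_k\asymp n+\log K$.
\end{thm}

\begin{proof}
Taking $(p,q)=(0,\infty)$ shows that $W(f_{n,K})\geq2\pi n$. For the reverse inequality, let $f_t$ be obtained by replacing $n$ with $tn$, $0\leq t\leq1$. If $a\neq p$ and $|a|\geq|p|$, then $1-f_t(p)/f_t(a)$ has positive real part. So the argument of $f_t(a)-f_t(p)$ changes by at most $2\pi n+\pi$. Lemma \ref{lemma_winding} gives $W(f_{n,K})=O(n)$, for every even $K$.

The estimates for $N_k$ and $N_{k+1}$ follow from the formulas. Since $f_{n,2}=f_{1,2}^n$, we have $|g|_k=O(n+\log K)$. By Theorem \ref{thm_main}, it only remains to show that $T=|f|_1$ satisfies $T\gtrsim n\log K$. We may assume that $K$ is large. We may also assume $T\leq K^{1/3}$, because $K^{1/3}\geq nK^{1/6}$.

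Write $f=u_T\cdots u_1$ with $u_i\in U_1$, and put $F_i=u_i\cdots u_1$ and $F_0=\id$. Each $u_i$ is $4$-quasiconformal, and each $F_i$ is $2^T$-bi-Lipschitz. By \eqref{eq_teich}, the image of $\{1<|z|<2\}$ under $F_i$ has modulus $O(T)$. Hence the moduli of the images of the $K$ small annuli, summed over all the annuli and all $0\leq i\leq T$, total $O(T^2)$. So one of the small annuli, say $\mathcal{A}$, has the property that the modulus $m_i$ of $F_i(\mathcal{A})$ satisfies
\[m_i\leq\mu:=CK^{-1/3}\qquad\text{for all }0\leq i\leq T.\]

Identify the universal cover of $F_i(\mathcal{A})$ conformally with $\R\times(0,m_i)$, so that the lower edge covers the image of the inner circle. The map $u_{i+1}$ lifts to a $4$-quasiconformal map between consecutive strips. This lift commutes with the unit translation and extends to the edges, since the boundary components are Jordan curves.

In the first strip, choose a point on each edge, both with the same real part. Follow these two points through the lifts. In the $i$-th strip, let $s_i$ be the real part of the upper point minus that of the lower point. Then $s_0=0$ and $s_T=\pm n$.

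For any integer $l$, translate the upper point by $-l$ and apply Lemma \ref{lemma_strip} in two consecutive strips. This gives
\[\frac{s_{i+1}-l}{m_{i+1}}\leq4\left(2+\frac{(s_i-l)_+}{m_i}\right).\]
Since $m_{i+1}\leq4m_i$ and $m_{i+1}\leq\mu$, it follows that
\[s_{i+1}-l\leq8\mu+16(s_i-l)_+.\]
Thus $s_i\leq l$ implies $s_{i+j}\leq l+16^j\mu$. In particular $s_{i+j}\leq l+1$ for $j\leq j_0=\lfloor\log_{16}(1/\mu)\rfloor$. By induction on $l$ we get $s_T\leq\lceil T/j_0\rceil$. Reflecting the strips gives the same bound for $-s_T$. Therefore $T\geq(n-1)j_0\gtrsim n\log K$.
\end{proof}

By Theorem \ref{thm_main}, a $C^k$-distorted map of the sphere has sublinear winding and subexponential growth of derivatives. Corollary \ref{cor_distortion} gives the converse when $(1+W(f^n))\log(2n\Lambda_n)=o(n)$ along a subsequence. Theorem \ref{thm_sharp} shows that no better estimate in terms of $W$ and $N_{k+1}$ alone is available. A full converse would therefore have to use the fact that the maps $f^n$ are iterates of one diffeomorphism.

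\begin{question} \label{q_converse}
Let $f\in\Diff_+^\infty(\Sp)$ satisfy $W(f^n)=o(n)$ and $\log\Lambda_n=o(n)$. Is $f$ $C^k$-distorted for every $k$?
\end{question}

\end{document}
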